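# The one-dimensional Perona–Malik scheme converges for almost every smooth initial datum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for almost every smooth initial datum, the semidiscrete Perona–Malik scheme in dimension one converges for all times along the whole sequence of meshes. The limit is the unique solution of a free boundary problem in which the supercritical region is frozen, and it depends continuously on the datum within a set of full measure. The main tool is a monotone Jacobian determinant, which also gives a quantitative proof of generic staircasing.

## 1. Introduction and results

Consider the Perona–Malik equation [11] with Neumann conditions,
$$u_t=(f(u_x))_x\quad\text{on }(0,1),\qquad f(p)=\frac{p}{1+p^2}.$$
It is forward parabolic where $|u_x|<1$ and backward parabolic where $|u_x|>1$. With $h=1/n$ and $x_i=ih$, its semidiscrete scheme is
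$$\dot u_i=n(v_i-v_{i-1})\quad(1\le i\le n),\tag{1}$$
where $w_i=n(u_{i+1}-u_i)$ and $v_i=f(w_i)$ for $0<i<n$, and $v_0=v_n=0$. Let $u^n$ equal $u_i$ on $(x_{i-1},x_i)$, and let $v^n$ interpolate the $v_i$ linearly. Then $u^n_t=v^n_x$.

The observed stability of such schemes is the "Perona–Malik paradox". Ghisi and Gobbino [7] describe a solution of the paradox as a notion of solution that exists for a large class of data, is reasonably stable, and is the limit of reasonable approximations.

### Previous results

- Ghisi and Gobbino [6] proved that (1) converges along subsequences, and that the limits solve the equation in the subcritical region.
- Bellettini, Novaga, Paolini and Tornese [2] characterized subsequential limits for data that are subcritical outside finitely many jumps. For data with supercritical intervals, they obtained a free boundary problem from specially constructed approximations (see also [1]). The idea of a frozen supercritical region comes from these papers.
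- Colombo and Gobbino [4, §1] posed two open problems: prove staircasing for generic data, and characterize the limits in the supercritical region. Gobbino and Picenni [8] proved the maximum principle and monotonicity of the total variation for all limits, and described a characterization as still out of reach.
- For the fourth order regularization, Caselli, Freguglia and Picenni [3] recently proved subsequential convergence, together with rapid energy loss and discontinuous dependence for particular data. Uniqueness of that limit is open.

We solve both problems of [4] for almost every smooth datum, sampled in the ordinary way.

### The limit problem

Let $\beta:[-\frac12,\frac12]\to[-1,1]$ be the inverse of $f|_{[-1,1]}$. Call $u_0\in C^1[0,1]$ *admissible* if $\{|u_0'|\ge1\}$ is a finite union of disjoint nondegenerate compact intervals $I_j\subset(0,1)$, with $|u_0'|>1$ in their interiors. We call these intervals *edges* and number them from left to right. Let $\sigma_j$ be the sign of $u_0'$ on $I_j$.

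**Definition.** A *frozen solution* consists of $u\in C([0,\infty);L^2)$ with $u(0)=u_0$, and of nonincreasing families of compact intervals $K_j(t)$, possibly points or empty. We require $K_j(t)=I_j$ for small $t$ and $K_j(t)=\bigcap_{s<t}K_j(s)$ for $t>0$. With $K(t)=\bigcup_jK_j(t)$, we also require:

- **(F1)** $u_t=v_x$, where $v\in L^2(0,\infty;H^1_0)$ is continuous on $[0,1]\times(0,\infty)$ and $|v|<\frac12$.
- **(F2)** For $t>0$, $v=0$ on $K(t)$ and $u_x=\beta(v)$ off $K(t)$.
- **(F3)** Every jump of $u(\cdot,t)$ in $I_j$ has sign $\sigma_j$.

Thus $u=u_0$ in the interior of $K(t)$. Outside $K(t)$, $u$ solves the forward equation with Neumann conditions. Jumps can occur only on $\partial K(t)$.

### Main theorems

Let $X=\{u\in C^2[0,1]:u'(0)=u'(1)=0\}$. Fix any $g\in X$, and let $\gamma$ be the law on $X$ of
$$u_0=g+\sum_{k\ge0}\rho_k\xi_k\cos k\pi x .$$
Here the $\xi_k$ are independent standard Gaussians, $\sum k^2\rho_k<\infty$, and $\rho_k\ge ce^{-k^\alpha}$ for some $c>0$ and $0<\alpha<1$. For example, $\rho_k=\delta e^{-\sqrt k}$ gives an arbitrarily small $C^\infty$ perturbation of $g$.

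**Theorem 1.** *There is a set $\mathcal U$ of admissible data, independent of $\gamma$, with the following properties.*

*(a) Each $u_0\in\mathcal U$ has exactly one frozen solution $u$. For every $T$, the map $u_0\mapsto u$ is continuous from $\mathcal U$, with the $C^1$ topology, to $C([0,T];L^2)$.*

*(b) $\gamma$-almost every $u_0$ belongs to $\mathcal U$.*

*(c) For $\gamma$-almost every $u_0$, the solutions of (1) with $u_i(0)=u_0(x_i-h/2)$ satisfy, for every $T$ and along the whole sequence,*
$$u^n\to u\ \text{ in }C([0,T];L^2),\qquad v^n\to v\ \text{ in }L^1(0,T;C[0,1]).$$

Since $v=0$ on $K(t)$, part (c) includes staircasing. Outside a set of times of vanishing measure, every discrete slope in $K(t)$ is either near zero or very large.

**Theorem 2.** *Every admissible $u_0$ has a frozen solution. It is unique up to the time $T^*(u_0)\in(0,\infty]$ defined in §4, and $T^*=\infty$ if $u_0$ is monotone.*

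*Perturb the sampled slopes $w_i(0)$ by independent variables uniform on $[-\delta_n,\delta_n]$, keeping $u_1(0)$ fixed. If $\delta_n\to0$ and $\log(1/\delta_n)=o(n)$, then almost surely every limit point of $(u^n)$ is a frozen solution.*

Both theorems rest on the following estimate. Put $E=\frac h2\sum_i\log(1+w_i(0)^2)$.

**Theorem 3.** *Let $n\ge2$, and let $w(0)\in\mathbb R^{n-1}$ be random with density at most $e^\Lambda$, where $\Lambda\ge0$. Outside an event of probability at most $e^{-n}$, the following holds. If $\max_i|w_i(0)|\le n$, then for all $\kappa\in(0,1)$,*
$$\big|\{t\in[0,n]:\min_if'(w_i(t))\le-\kappa\}\big|\le C\,\frac{\Lambda+n\log n}{\kappa^2n^2}+C\,\frac{(1+E)\log^4n}{\kappa^8n},$$
*where $C$ is an absolute constant.*

The dynamics contain no noise. In general, randomly initialized gradient descent can spend exponentially long near saddle points [5]. Theorem 3 excludes this by using the persistence of subcritical regions, which is the theme of [7].

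We make no claim about higher dimensions or other regularizations.

### Standard facts

Call site $i$ *subcritical* if $|w_i|\le1$, and *supercritical* otherwise. We use the following results from [6, Theorems 2.5 and 2.7], restated in [8].

- Subcritical sites remain subcritical.
- The quantities $\|u^n\|_\infty$ and $h\sum|w_i|$ are nonincreasing, and $\int_0^\infty\|v^n_x\|_2^2\,dt\le E$.
- If the first two quantities are bounded initially, $(u^n)$ is relatively compact in every $C([0,T];L^2)$.

We also use a consequence of De Giorgi–Nash and Schauder theory [9].

**(R)** Let $w\in L^2_tH^1_x$ solve $w_t=(f'(w)w_x)_x+F$ weakly in a rectangle, with $\sup|w|<1$ and $F$ bounded. Then $w_x$ is Hölder continuous away from the parabolic boundary, with bounds depending only on $\sup|w|$, $\|F\|_\infty$ and the geometry. If $F=0$, then $w$ is smooth. By odd reflection, both statements hold up to a lateral side on which $w=0$.

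## 2. A monotone Jacobian: proof of Theorem 3

In this section we use the time $s=n^2t$. Let $N=n-1$ and $(\Delta y)_i=y_{i+1}-2y_i+y_{i-1}$, with $y_0=y_n=0$. Then $\dot w=\Delta f(w)$, so $Y=\Delta^{-1}w$ solves $\dot Y=f(\Delta Y)$. The linearized equation is
$$\dot y_i=c_i(s)(\Delta y)_i,\qquad c_i=f'(w_i),\quad |c_i|\le1.\tag{2}$$
Let $\tau_i\in[0,\infty]$ be the first time at which site $i$ is subcritical. Then $c_i\le0$ before $\tau_i$ and $c_i\ge0$ after it.

Set
$$q_i=i(n-i),\qquad \|y\|=\max_i|y_i|/q_i,\qquad\theta=1-4/n^2 .$$
We have $\frac12(q_{i-1}+q_{i+1})=q_i-1\le\theta q_i$.

**Lemma 4 (forward-backward maximum principle).** *Let $y$ solve (2) on a compact interval $I$. Let $s_i$ be the point of $I$ nearest to $\tau_i$, and let $M=\max_I\|y\|$. Then $M=\max_i|y_i(s_i)|/q_i$. If $y_i(s_i)=0$, then $|y_i|\le\theta Mq_i$ on $I$.*

*Proof.* Write (2) as $\dot y_i=2c_i(\bar y_i-y_i)$, where $\bar y_i=\frac12(y_{i-1}+y_{i+1})$. For $s\in I$, put $\lambda=\exp(-2\int_{s_i}^sc_i)$. The sign condition gives $0<\lambda\le1$ on both sides of $s_i$. By variation of constants, $y_i(s)$ equals $\lambda y_i(s_i)$ plus $1-\lambda$ times a weighted average of $\bar y_i$. Hence
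$$|y_i(s)|/q_i\le\lambda|y_i(s_i)|/q_i+(1-\lambda)\theta M.$$
This gives the second claim. The first follows by choosing $(i,s)$ where $M$ is attained. ∎

Define a linear map and its Jacobian by
$$\Psi(s):y(0)\mapsto\big(y_i(s\wedge\tau_i)\big)_i,\qquad J(s)=|\det\Psi(s)|.$$
Lemma 4 shows that $\Psi(s)$ is invertible. Also $J(0)=1$.

**Lemma 5.** *The function $J$ is nondecreasing. For $s<s'$, every solution of (2) satisfies*
$$\|y(s')\|\le n^3\,\frac{J(s')}{J(s)}\,\|y(s)\|.$$

*Proof.* By Lemma 4 on $[0,s']$, the matrix $R=\Psi(s)\Psi(s')^{-1}$ has $\|R\|\le1$. After conjugation by $\operatorname{diag}(q_i)$, its rows have $\ell^1$ norm at most one. By Hadamard's inequality, all its minors then have modulus at most one. Thus $J(s)\le J(s')$, and Cramer's rule gives
$$\|R^{-1}\|\le NJ(s')/J(s).$$

Let $S=\{i:\tau_i>s\}$, with complement $F$. Split $y=y^++y^-$ into two solutions, with $\Psi(s')y^+(0)$ supported on $S$ and $\Psi(s')y^-(0)$ supported on $F$. Put $M^+=\max_{[0,s]}\|y^+\|$ and $M^-=\max_{[s,s']}\|y^-\|$. Lemma 4 on these two intervals gives
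$$M^+=\|y^+_S(s)\|=\|\Psi(s)y^+(0)\|,\qquad\|y^+_F(s)\|\le\theta M^+,$$
$$M^-=\|y^-_F(s)\|,\qquad\|y^-_S(s)\|\le\theta M^-.$$
Therefore $M^\pm\le\|y(s)\|+\theta M^\mp$, and so $M^\pm\le\frac{n^2}4\|y(s)\|$. Finally,
$$\|y(s')\|\le\|\Psi(s')y^+(0)\|+M^-\le\|R^{-1}\|M^++M^-.\qquad∎$$

**Lemma 6.** *Outside an event of probability at most $e^{-n}$, the bound $\max|w_i(0)|\le n$ implies $\log J(n^3)\le\Lambda+Cn\log n$.*

*Proof.* The function $f_-(p)=\int_0^p\min(f',0)$ is $C^1$, and $|f_-|\le\frac12$. Define $Z:\mathbb R^N\to\mathbb R^N$ by
$$Z_i(Y(0))=Y_i(0)+\int_0^{n^3}f_-(w_i(s))\,ds .$$
Differentiation gives $DZ=\Psi(n^3)$, so $Z$ is a local diffeomorphism. It is proper, being a bounded perturbation of the identity. By Hadamard's global inverse theorem it is injective.

On the set $D=\{\max|w_i(0)|\le n\}$ we have $|Y_i(0)|\le nq_i/2$, hence $|Z_i|\le n^3$. Changing variables,
$$\int_DJ(n^3)\,dY(0)\le(2n^3)^N.$$
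Since $|\det\Delta|=n$, the density of $Y(0)$ is at most $ne^\Lambda$. Markov's inequality concludes the proof. ∎

*Proof of Theorem 3.* Put $z_k=y_k-y_{k-1}$ for $1\le k\le n$. These vectors fill the hyperplane $\sum z_k=0$. Equation (2) becomes $\dot z=\mathsf L(s)z$, where $\mathsf L$ is the symmetric matrix with
$$\langle\mathsf Lz,z\rangle=-\sum_ic_i(z_{i+1}-z_i)^2.$$
The Euclidean norm satisfies $n^{-1/2}\|y\|\le|z|\le n^{5/2}\|y\|$. Hence
$$|z(s')|\le n^6\,\frac{J(s')}{J(s)}\,|z(s)|.\tag{3}$$

Suppose $c_i(s^*)\le-\kappa$, and let $\ell=\lceil2/\kappa\rceil$. Test the quadratic form with $z_k=0$ for $k\le i$ and $z_k=(1-(k-i-1)/\ell)^+$ for $k>i$. The top eigenvalue $\lambda$ of $\mathsf L(s^*)$ satisfies
$$\lambda\ge(\kappa-1/\ell)/\ell\ge\lambda_0:=\kappa^2/6.$$
A corresponding unit eigenvector $z^*$ has sum zero, because constants lie in the kernel.

Cut $[0,n^3]$ into windows of length $H=14\lambda_0^{-1}\log n$ and one shorter remainder. Call a window *quiet* if $\int|\dot w|^2ds\le c_0H^{-3}$ on it. For a small absolute $c_0$, the matrix $\mathsf L$ varies by at most $1/(3H)$ in norm on a quiet window. The energy estimate gives $\int_0^\infty|\dot w|^2ds\le4nE$. Thus the other windows have total length at most $CnEH^4$.

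Suppose a quiet window $[s,s+H]$ contains such a time $s^*$. Take $z(s)=z^*$. The iterated Duhamel formula gives
$$|z(s+H)-e^{\lambda H}z^*|\le(e^{1/3}-1)e^{\lambda H}\le\tfrac12e^{\lambda H}.$$
By (3),
$$\log J(s+H)-\log J(s)\ge\lambda_0H-7\log n=\lambda_0H/2 .$$
Since $J$ is nondecreasing, these windows have total length at most $2\lambda_0^{-1}\log J(n^3)$. Apply Lemma 6, add the non-quiet windows and the remainder, and divide by $n^2$. ∎

## 3. Identification of the limit

Let $u_0$ be admissible. Call a sequence of solutions of (1), along any sequence $n\to\infty$, *good* if:

- **(G1)** $\|u^n(0)-u_0\|_\infty+\max_i|w_i(0)-u_0'(x_i)|\to0$.
- **(G2)** $|\{t\le T:\min_if'(w_i(t))\le-\kappa\}|\to0$ for all $T,\kappa>0$.

**Proposition 7.** *Every good sequence has a subsequence converging to a frozen solution, in the senses of Theorem 1(c).*

We write $\Delta_h=n^2\Delta$. The proof uses entropies of the form $\int G(f(p))\,dp$, as in the work of Novick-Cohen and Pego [10] and of Plotnikov.

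### Step 0: profiles

Pass to a subsequence such that $u^n\to u$ in every $C([0,T];L^2)$ and $\max_i(f'(w_i(t)))^-\to0$ for almost every $t$.

All supercritical sites lie within $o(1)$ of some $I_j$, and their slopes have sign $\sigma_j$. The convex hull of those near $I_j$ is nonincreasing in time. Apply Helly's theorem to its endpoints, and extract a limit of the time at which it becomes empty. The hulls then converge, outside countably many times, to a nonincreasing family $K_j(t)\subset I_j$ with $K_j(t)=\bigcap_{s<t}K_j(s)$.

Call $t$ *regular* if all these convergences hold at $t$. At a regular time, uniformly in $i$, either $|w_i|\le1+o(1)$ or $|w_i|\to\infty$. Only $o(n)$ sites are of the second kind.

A *profile* at a regular time $t$ is a uniform limit $V$ of a subsequence of $v^n(t)$. By Fatou's lemma and the energy bound, almost every time has a profile. Profiles have the following properties.

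- **(P1)** Along the subsequence, $w_i-\beta(V(x_i))\to0$ uniformly outside $o(n)$ sites.
- **(P2)** $u_x(t)=\beta(V)$ off $K(t)$.
- **(P3)** $|V|\in\{0,\frac12\}$ at every limit of sites that are supercritical at time $t$.
- **(P4)** Let $\Theta(t,V)\ge0$ be bounded, measurable in $t$, and continuous in $V\in C[0,1]$. If it vanishes on all profiles for almost every $t$ in a bounded interval, then $\int\Theta(t,v^n(t))\,dt\to0$ on that interval.

The first three are immediate. For (P4), the integrand restricted to $\{\|v_x^n(t)\|_2\le R\}$ tends to zero almost everywhere by Arzelà–Ascoli. The remaining times have measure at most $C/R^2$.

### Step 1: the supercritical region freezes instantly

Fix $j$, say with $\sigma_j=1$. Choose $[x_-,x_+]\supset I_j$ on which $u_0'>0$, with $u_0'(x_\pm)<1$. At subcritical sites,
$$\dot v_i=c_i\Delta_hv_i,\qquad0\le c_i\le1.\tag{4}$$
Comparison with $c-C((x-x_\pm)^2+2t)$ shows that $v_i>0$ at the sites nearest $x_\pm$, up to a time $t_*>0$ independent of $n$. Between these sites, $\dot w=\Delta_h\big(w/(1+w^2)\big)$ is a cooperative linear system for $w$. Hence $w_i\ge0$ there for $t\le t_*$.

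For small $\delta>0$ put
$$G(v)=(1-v/\delta)^+,\qquad\Gamma(v)=\int_0^vG,\qquad M(w)=\int_0^wG(f(p))\,dp .$$
On $[0,\infty)$, $\Gamma$ is concave and $0\le\Gamma\le\delta$. Consequently
$$\tfrac d{dt}M(w_i)=G(v_i)\Delta_hv_i\ge\Delta_h\Gamma(v)_i.$$
For $0\le\zeta\in C_c^\infty(\operatorname{int}I_j)$ and regular times $s<t<t_*$, we obtain
$$h\sum\zeta(x_i)M(w_i(t))\ge h\sum\zeta(x_i)M(w_i(s))-C_\zeta\delta t.\tag{5}$$
Since $M(w)/w\to1$ as $w\to\infty$, regularity of $s$ gives
$$M(w_i(s))\ge(1-o(1))w_i(s)-1-o(1).$$

Suppose a profile $V$ at time $t$ is positive somewhere in $I_j$. Choose $\zeta\not\equiv0$ with $V>0$ on its support. For small $\delta$ and large $n$ in the subsequence, $v_i(t)>\delta$ there, so $M(w_i(t))\le\beta(\delta)$. Then (5) yields
$$\beta(\delta)\int\zeta\ge-\int\zeta'u(s)-\int\zeta-C_\zeta\delta t.$$
Letting $\delta\to0$ and $s\to0$ gives $\int\zeta(u_0'-1)\le0$, a contradiction.

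Take $t_*$ common to all edges. Every profile at a time $t<t_*$ vanishes on $\bigcup I_j$. By (P2) it is unique; call it $v(t)$. By (P4), $v^n\to v$ in $L^1(0,t_*;C[0,1])$. Hence $u=u_0$ on $\bigcup I_j$, and (P2) forces $K_j(t)=I_j$ for $t<t_*$. After a further extraction, $v^n(t)\to v(t)$ uniformly for almost every $t<t_*$.

### Step 2: a comparison principle in the limit

For $\psi>0$ define
$$\Phi(w,\psi)=\int_0^{|w|}(f(p)-\psi)^+dp.$$
This function is bounded when $\psi$ is bounded away from zero. It satisfies $\Phi(\beta(V),\psi)=0$ exactly when $|V|\le\psi$. Since $f'\le1$, we also have $\partial_\psi\Phi\le-(|f(w)|-\psi)^+$.

Let $\psi(x,t)>0$ be continuous, and $C^1$ and nondecreasing in $t$. Write $\psi_i=\psi(x_i,t)$. We use $\operatorname{sgn}(v_i)\Delta_hv_i\le\Delta_h|v|_i$. We also use $\sum r_i^+\Delta_hr_i\le0$ for $r=|v|-\psi$, which holds because $r_0,r_n<0$. These give
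$$\frac d{dt}\,h\sum\Phi(w_i,\psi_i)\le h\sum(|v_i|-\psi_i)^+(\Delta_h\psi_i-\dot\psi_i).\tag{6}$$
Together with (P1), this proves:

**(C)** Let $s<t$ be regular. Suppose $v^n(s)\to V_0$ uniformly, with $|V_0|\le\psi(\cdot,s)$. Suppose the integral over $(s,t)$ of the right side of (6) has nonpositive upper limit. Then every profile at time $t$ satisfies $|V|\le\psi(\cdot,t)$.

### Step 3: strict subcriticality

On any $[p,p+\ell]\subset(0,1)\setminus K(0)$, the nonnegative functions $\frac12\pm v_i$ solve (4) for large $n$. They dominate the subsolution $ce^{-\pi^2t/\ell^2}\sin(\pi(x-p)/\ell)$ for some $c>0$. Thus $\max|v(t_1)|<\frac12$ at every regular $t_1<t_*$ at which $v^n$ converges uniformly. Fix such a $t_1$; it may be arbitrarily small.

By (C) with constant $\psi$, all later profiles are bounded by $\max|v(t_1)|$. By (P3), they vanish at every limit of supercritical sites.

Moreover, (R) now applies to $u_x=\beta(v)$ on each component of $(0,1)\setminus K(0)$ for $0<t<t_*$. In particular, $v(t_1)$ is Lipschitz, with some constant $L$.

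### Step 4: all later times

Let $t>t_1$ be regular, with $K_j(t)=[a,b]$. Take
$$\psi=\varepsilon+L\operatorname{dist}(x,[a,b]).$$
The numbers $h\Delta_h\psi_i$ are nonnegative, have sum at most $2L$, and vanish except within $h$ of $a$ or $b$.

At every time in $(t_1,t)$, the points $a$ and $b$ are limits of supercritical sites. So all profiles at those times vanish at $a$ and $b$. By (P4) and the energy bound, the integral of the right side of (6) tends to zero. Applying (C) and letting $\varepsilon\to0$, we find that every profile at time $t$ satisfies
$$|V(x)|\le L\operatorname{dist}(x,K(t)).\tag{7}$$

As in Step 1, the profile $v(t)$ is therefore unique, and $v^n\to v$ in every $L^1(0,T;C[0,1])$. We may assume uniform convergence at almost every time. In the limit, $u_t=v_x$ and $v\in L^2(0,\infty;H^1_0)$.

The set $\{(x,t):t>0,\ x\notin K(t)\}$ is relatively open. By (R), $v$ has a smooth representative there. Set $v=0$ elsewhere.

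To prove continuity at a point with $x_0\in K(t_0)$, take $t_1<s<t_0$, where $s$ is a regular time of uniform convergence. By (7), we may apply (C) with
$$\psi=\varepsilon+\frac{L^2}{4\varepsilon}\big((x-x_0)^2+2(t-s)\big),$$
for which the right side of (6) vanishes. Choosing $\varepsilon$ small and then $s$ close to $t_0$ proves continuity at $(x_0,t_0)$.

This establishes (F1) and (F2). Finally, $\sigma_jw_i\ge-1$ near $I_j$ at all times, which gives (F3). ∎

## 4. The free boundary problem

Let $u$ be any frozen solution. Edge $j$ is *alive* while $K_j(t)=[a_j(t),b_j(t)]$ is nonempty, that is, for $t\le T_j$ with some $T_j\in(0,\infty]$. Define its outer traces and its height by
$$A_j(t)=u(a_j(t)-,t),\qquad B_j(t)=u(b_j(t)+,t),\qquad m_j=\sigma_j(B_j-A_j).$$
By (F3), $m_j\ge b_j-a_j\ge0$. The *collision time* of the edge is the first time at which $a_j=b_j$.

**Lemma 8.** *Fix $t_0>0$ with $K(t_0)=K(0)$. The following hold for $t\ge t_0$, with constants depending only on $t_0$, $K(0)$ and $v(t_0/2)$.*

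*(i) $|u_t|\le L$. Off $K(t)$, we have $|u_x|\le\vartheta<1$, $|u_{xx}|\le C$ and $|u_x|\le C\operatorname{dist}(x,K(t))$.*

*(ii) The fronts $a_j,b_j$ are Lipschitz. If $T_j<\infty$, then $m_j(T_j)=0$.*

*(iii) The derivative $\dot m_j$ is bounded and uniformly Hölder continuous up to $T_j$.*

*(iv) If $\sigma_j=1$, then up to and including the collision time,*
$$u_0(a_j(t))=P_j(t):=\max\{u_0(a_j(0)),\ \max_{[t_0,t]}A_j\},$$
$$u_0(b_j(t))=Q_j(t):=\min\{u_0(b_j(0)),\ \min_{[t_0,t]}B_j\}.$$

*Proof.* (i) By (R), $v(t_0/2)$ is $L$-Lipschitz for some $L$, and $v_t=f'(u_x)v_{xx}$ off $K$. We use Kruzhkov's two-point argument. Suppose
$$v(x,t)-v(y,t)-L|x-y|-\varepsilon t$$
has a positive maximum on $[0,1]^2\times[t_0/2,T]$. At that point $x\ne y$ and $t>t_0/2$.

If $x\notin K(t)\cup\{0,1\}$, then $v_t(x,t)\le0$. Otherwise $v(x,\cdot)$ vanishes up to time $t$. In both cases the left time derivative of $v$ at $x$ is nonpositive. Likewise it is nonnegative at $y$. This contradicts maximality, so $|v_x|\le L$.

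The same argument with one point shows that $\max|v|$ is nonincreasing. These two bounds give (i).

(ii) Let $t<t'$, and suppose $(p,q)\subset K_j(t)\setminus K_j(t')$. Across this interval, $u(t)$ changes by at least $q-p$ and $u(t')$ by at most $\vartheta(q-p)$. Hence
$$(1-\vartheta)(q-p)\le2L(t'-t).$$
So the fronts are Lipschitz, and $K_j(T_j)$ is a point if $T_j<\infty$. Near that point, $u(T_j)$ is the uniform limit of the continuous functions $u(t')$ as $t'\downarrow T_j$. Thus $m_j(T_j)=0$.

(iii) Parts (i) and (ii) hold from time $t_0/2$. Let $\ell$ be the least length of a component of $(0,1)\setminus K(0)$. On $-\ell<y<0$, the function $w(y,t)=u_x(a_j(t)+y,t)$ solves
$$w_t=(f'(w)w_y)_y+\dot a_jw_y,\qquad w(0,t)=0.$$
The last term is bounded, so (R) applies up to $y=0$. Let $y\to0$ in $\partial_t[u(a_j(t)+y,t)]=v_x+\dot a_ju_x$. This gives $\dot A_j=v_x(a_j(t)-,t)$, which is bounded and Hölder continuous. The same argument applies to $B_j$.

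(iv) By (F3) and continuity, $A_j\le u_0(a_j)$. Hence $P_j\le u_0(a_j)$. If $a_j(t)>a_j(0)$, let $s$ be the first time with $a_j(s)=a_j(t)$. For $s'<s$ close to $s$ and $x\in(a_j(s'),a_j(s))$, we have $|u(x,s)-u_0(x)|\le L(s-s')$. Therefore
$$A_j(s)=u_0(a_j(s)).\tag{8}$$
This proves the first formula. The second is symmetric. ∎

A zero of $m_j$ is *degenerate* if also $\dot m_j=0$ there. Let $T^*$ be the first time at which some living edge has a degenerate zero, with $T^*=\infty$ if there is none. Then $T^*>0$. Since $m_j\ge0$, a nondegenerate zero can occur only at $T_j$.

### Comparing two solutions

A *step* in an open interval $U$ is a smooth nondecreasing function $\eta$ with $\eta(0)=0$, $\eta(1)=1$ and $\eta'$ compactly supported in $U$.

Let $u,\tilde u$ be frozen solutions with the same edges, and suppose
$$K(t_0)=\tilde K(t_0)=K(0),\qquad\tilde u=u-\varepsilon\eta\ \text{ on }[0,t_0].$$
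Here either $\varepsilon=0$, or $\varepsilon>0$ and $\eta$ is a step in the interior of an edge $I_j$ with $\sigma_j=1$. In the second case we consider only times at which edge $j$ is alive in both solutions. Lemma 8 holds for both with the same constants.

If edge $k$ is alive in both solutions, let $\hat K_k$ be the convex hull of $K_k\cup\tilde K_k$. Otherwise let $\hat K_k=\emptyset$. Put $\hat K=\bigcup\hat K_k$. Set $z=\tilde u-u$ to the left of $\hat K_j$ and $z=\tilde u-u+\varepsilon$ to its right; if $\varepsilon=0$, simply set $z=\tilde u-u$. Define
$$e(t)=\sup_{t_0\le s\le t}\|z(s)\|_{L^\infty((0,1)\setminus\hat K(s))}.$$
For edges alive in both solutions, define
$$d_k=\max\{|\tilde a_k-a_k|,\,|\tilde b_k-b_k|\},$$
$$D_k(t)=\max_{[t_0,t]}\max\big\{|\tilde A_k-A_k+\varepsilon\eta(a_k(0))|,\ |\tilde B_k-B_k+\varepsilon\eta(b_k(0))|\big\}.$$

**Lemma 9.** *We have*
$$D_k(t)\le e(t)+C\max_{[t_0,t]}d_k^2,\qquad d_k\le D_k\ \ (k\ne j),\qquad d_j\le D_j+\varepsilon.\tag{9}$$
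*There is also $r_0>0$ with the following property. Suppose $t_0\le s<t\le s+r_0^2$, and each edge is either alive in both solutions throughout $[s,t]$ or dead in both throughout $[s,t]$. Then*
$$e(t)\le e(s)+C\sqrt{t-s}\ \bar d,\qquad\bar d=\max_k\max_{[s,t]}d_k,\tag{10}$$
*where $\bar d=0$ if no edge is alive.*

*Proof.* For the first inequality, evaluate $z$ at the ends of $\hat K_k$. Between such an end and the corresponding front of either solution, that solution has slope at most $Cd_k$, over a length at most $d_k$.

Until the first of the two collision times, Lemma 8(iv) and $|u_0'|\ge1$ give $d_k\le D_k$ for $k\ne j$. For edge $j$ they give
$$|\tilde a_j-a_j|\le D_j+\varepsilon\eta(\tilde a_j),\qquad|\tilde b_j-b_j|\le D_j+\varepsilon(1-\eta(\tilde b_j)).\tag{11}$$
Afterwards one interval is a fixed point and the other shrinks, so $d_k$ cannot increase. This proves (9).

For (10), consider a component $(p(t'),q(t'))$ of $(0,1)\setminus\hat K(t')$. Its endpoints are Lipschitz and its length is at least $\ell$. Inside it,
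$$z_t=f'(\tilde u_x)z_{xx}+\mathsf b\,z_x,\qquad|\mathsf b|\le C.$$
At its endpoints, $|z_x|\le C\bar d$. Put $r=\sqrt{t-s}$, take any $d>\bar d$, and consider
$$e(s)+C_1d\,r\exp\big(2(t'-s)/r^2\big)\Big[\exp\frac{x-q(s)}r+\exp\frac{p(s)-x}r\Big].$$
For small $r$ this is a strict supersolution. The endpoints move by $O(r^2)$, so its outward derivative at both endpoints is at least $C_1d/2$, and it is at most $e(s)+Cdr$. For a large fixed $C_1$ it dominates $\pm z$. Let $d\downarrow\bar d$. ∎

**Proposition 10.** *Two frozen solutions with the same datum agree up to $T^*$. In particular, $T^*$ depends only on $u_0$.*

*Proof.* Choose $t_0$ with $K(t_0)=\tilde K(t_0)=K(0)$. On $(0,t_0)$,
$$\tfrac12\tfrac d{dt}\|u-\tilde u\|_2^2=-\int(v-\tilde v)(\beta(v)-\beta(\tilde v))\le0,$$
so the solutions agree there.

Suppose they agree, together with their fronts, up to a time $s<T^*$. An edge with $m_k(s)>0$ survives for a while in both. An edge with $m_k(s)=0$ dies at $s$ in both, because the zero is nondegenerate.

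For $t$ slightly larger than $s$, apply (10) on $[s',t]$ and let $s'\downarrow s$. With (9) and Lemma 8(ii), this gives
$$e(t)\le C\sqrt{t-s}\,\bar d,\qquad\bar d\le e(t)+C\bar d^{\,2},\qquad\bar d\le C(t-s).$$
Hence $\bar d=e(t)=0$ for $t$ close to $s$. Agreement also passes to increasing limits of times, which completes the proof. ∎

The argument applies equally to solutions defined on a bounded time interval.

## 5. Degenerate extinction has probability zero

If $T^*(u_0)<\infty$, let $\mathcal V(u_0)$ be the set of indices of the edges that are alive and have height zero at time $T^*$. These edges have positive height before $T^*$.

We show that slightly lowering a degenerate edge advances extinction by much more than the size of the perturbation.

**Proposition 11.** *Let $\tau=T^*(u_0)<\infty$, and let edge $j$ have a degenerate zero at $\tau$. There is a nonempty open interval $U\subset I_j$ with the following property. Let $\eta$ be a step in $U$, let $R>0$, and put $\tilde u_0=u_0-\varepsilon\sigma_j\eta$. For all sufficiently small $\varepsilon>0$,*
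$$T^*(\tilde u_0)<\infty\ \text{ and }\ \mathcal V(\tilde u_0)=\mathcal V(u_0)\quad\Longrightarrow\quad T^*(\tilde u_0)\le\tau-R\varepsilon.\tag{12}$$

Existence of frozen solutions, used here, follows from Theorem 3 and Proposition 7 alone; see §6.

*Proof.* **Choice of $U$.** Let $t_c\le\tau$ be the collision time of edge $j$, and let $x_c$ be the collision point. At least one front reaches $x_c$ only at time $t_c$. Using the symmetries $u\mapsto-u$ and $x\mapsto1-x$, we may assume that $\sigma_j=1$ and $a_j(t)<x_c$ for $t<t_c$.

Fix $t_0$ with $K(t_0)=K(0)$. For a small $\omega\in(0,t_c-t_0)$, put
$$W=[t_c-\omega,t_c],\qquad U=(a_j(t_c-\omega),x_c).$$
If $t_c<\tau$, then $m_j(t_c)>0$, while $A_j(t_c)=u_0(x_c)$ by (8). Thus $B_j(t_c)>u_0(x_c)$. In this case Lemma 8(iv) lets us take $\omega$ so small that $b_j\equiv x_c$ on $W$.

For small $\varepsilon$, the datum $\tilde u_0$ is admissible with the same edges. The function $u-\varepsilon\eta$ is a frozen solution on $[0,t_0]$ with positive heights. By Proposition 10, every frozen solution $\tilde u$ with datum $\tilde u_0$ agrees with it there. So Lemma 9 applies, and $e(t_0)=0$.

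Write $\mathcal V=\mathcal V(u_0)$. Let $\tau'$ be the smaller of $\tau$ and the first time at which $\tilde m_k=0$ for some $k\in\mathcal V$. We claim that
$$e(\tau')\le\varepsilon/8\tag{13}$$
if first $\omega$ and then $\varepsilon$ are small. Below, constants are independent of $\omega$, $\eta$ and $\varepsilon$, although the required smallness of $\varepsilon$ depends on $\omega$ and $\eta$. Put $\bar e=e+\varepsilon^2$. We work on an initial part of $[t_0,\tau']$ on which $e\le\varepsilon/8$.

**The fronts.** By (9) and continuity of $d_k$,
$$d_k\le2\varepsilon,\qquad D_k\le e+C\varepsilon^2\le\varepsilon/4.\tag{14}$$
We show that $d_j\le D_j$ outside $W$.

For $t\le t_c-\omega$, the bound $d_j\le2\varepsilon$ gives $\eta(\tilde a_j)=0$ and $\eta(\tilde b_j)=1$. So the fronts of $\tilde u$ have not collided, and (11) applies.

Now consider $t>t_c$, which requires $t_c<\tau$. If the fronts of $\tilde u$ had not collided before $t_c$, then
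$$0\le\tilde Q_j(t_c)-\tilde P_j(t_c)\le-\varepsilon+2D_j(t_c)<0.$$
Hence they collide during $W$. At that time $b_j=x_c$ and $\eta(\tilde b_j)=1$. By (11), their collision point is within $D_j$ of $x_c$, as required.

Thus $d_k\le C\bar e$ for all $k$, except that on $W$ we only know $d_j\le2\varepsilon$.

**Intervals without deaths.** Suppose the same edges are alive in both solutions throughout $[s,t]$. Subdivide at the endpoints of $W$, and into pieces of a fixed small length. On each piece apply (10) and absorb the term containing $\bar e$. We obtain
$$\bar e(t)\le C\big(\bar e(s)+\sqrt\omega\,\varepsilon\big).\tag{15}$$

**Deaths.** Edges in $\mathcal V$ are alive in both solutions up to $\tau'$. Any other edge $k$ is of one of two kinds, for some $c>0$:

- $T_k>\tau$, and $m_k\ge c$ on $[t_0,\tau]$;
- $T_k<\tau$, $\dot m_k(T_k)<0$, and $m_k(t)\ge c(T_k-t)$ on $[t_0,T_k]$.

While such an edge is alive in both solutions, $|\tilde m_k-m_k|\le2D_k\le C\bar e$. So edges of the first kind do not die in $\tilde u$.

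Group the edges of the second kind by their common death time $T<\tau$ in $u$. Let $s$ be the first time at which a member of a given group dies in either solution. Then $s\le T\le s+C\bar e(s)$. Hence every member $k$ of the group satisfies
$$m_k(s)+\tilde m_k(s)\le C\bar e(s).\tag{16}$$

The derivatives of $m_k$ and $\tilde m_k$ are uniformly Hölder, and $\tilde m_k-m_k=O(\varepsilon)$ on $[t_0,s]$. By interpolation, $\frac d{dt}\tilde m_k(s)=\dot m_k(T)+o(1)$ as $\varepsilon\to0$. So $\tilde m_k$ decreases at a fixed positive rate for a fixed time after $s$, as long as the edge lives. By (16), the whole group is dead in both solutions at a time $s'=s+C\bar e(s)$. For small $\varepsilon$, no other edge dies before $\min(s',\tau')$ in this interval.

By (16), both solutions oscillate by at most $C\bar e(s)$ across $\hat K_k(s)$. Thus $|z(s)|\le C\bar e(s)$ on these intervals too. Since $|u_t|,|\tilde u_t|\le L$ and the remaining fronts are Lipschitz,
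$$\bar e(t)\le C\bar e(s)\qquad\text{for }s\le t\le\min(s',\tau').\tag{17}$$
This step uses the assumption $e\le\varepsilon/8$ only up to time $s$.

**Conclusion.** There are finitely many groups. Combining (15) and (17) gives
$$\bar e\le C_*(\sqrt\omega\,\varepsilon+\varepsilon^2).$$
Choose $\omega$ with $C_*\sqrt\omega<1/16$, and then $\varepsilon$ small. The right side is then less than $\varepsilon/8$. Since $e$ is continuous on intervals without deaths, continuation proves (13).

By (14),
$$0\le\tilde m_j(\tau')\le m_j(\tau')-\varepsilon+2D_j(\tau')\le m_j(\tau')-\varepsilon/2.$$
The zero of $m_j$ at $\tau$ is degenerate, so $m_j=o(\varepsilon)$ on $[\tau-R\varepsilon,\tau]$. Therefore $\tau'<\tau-R\varepsilon$. In particular, $\tilde m_k(\tau')=0$ for some $k\in\mathcal V$. If $\mathcal V(\tilde u_0)=\mathcal V$, this forces $T^*(\tilde u_0)\le\tau'$. ∎

**Proposition 12.** *For $\gamma$-almost every $u_0$, the datum is admissible and $T^*(u_0)=\infty$.*

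*Proof.* Let $X_0\subset X$ be the open set of data with $u_0''\ne0$ wherever $|u_0'|=1$. These data are admissible. Condition on all $\xi_k$ except $\xi_1$, so that $u_0'=G(x)-\pi\rho_1\xi_1\sin\pi x$ with $G\in C^1$ fixed. If $u_0\notin X_0$, then $\pi\rho_1\xi_1$ is a critical value of $(G\mp1)/\sin\pi x$ on $(0,1)$. Sard's theorem gives $\gamma(X_0)=1$.

In each rational subinterval of $(0,1)$, choose a step of Gevrey order $\nu\in(1,1/\alpha)$. Its cosine coefficients are $O(e^{-ck^{1/\nu}})$, so it belongs to the Cameron–Martin space of $\gamma$. Let $\zeta$ range over these steps and their negatives.

For a finite index set $\mathcal V$, let $\mathcal B_{\mathcal V,\zeta}$ be the set of $u_0\in X_0$ such that:

- $T^*(u_0)<\infty$ and $\mathcal V(u_0)=\mathcal V$;
- for every $R$, (12) holds with $\tilde u_0=u_0+\varepsilon\zeta$ for all small $\varepsilon>0$.

By Proposition 11, these countably many sets cover $X_0\cap\{T^*<\infty\}$.

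They are measurable. Indeed, by Lemma 8, being a frozen solution with given $T^*$ and $\mathcal V$ is a Borel condition on $u_0$, the lifetimes, and the continuous functions $u,v,a_j,b_j$. So the map $u_0\mapsto(T^*,\mathcal V)$ has an analytic graph and is Borel. Hence $\mathcal B_{\mathcal V,\zeta}$ is coanalytic, and thus $\gamma$-measurable.

Fix a line $\{g_0+r\zeta\}$. Let $S$ be the set of $r$ with $g_0+r\zeta\in\mathcal B_{\mathcal V,\zeta}$, and put $\tau(r)=T^*(g_0+r\zeta)$. At every $r\in S$,
$$\frac{\tau(r')-\tau(r)}{r'-r}\to-\infty\qquad\text{as }r'\downarrow r,\ r'\in S.\tag{18}$$
So $S$ is a countable union of sets on which $\tau$ is bounded and decreasing. On each such set, $\tau$ extends to a monotone function on $\mathbb R$, which has a finite derivative almost everywhere. All but countably many points of any subset of $\mathbb R$ are accumulation points from the right. Thus (18) shows that $S$ is Lebesgue null.

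The conditional laws of $\gamma$ on lines in a Cameron–Martin direction are absolutely continuous. Hence $\gamma(\mathcal B_{\mathcal V,\zeta})=0$. ∎

## 6. Proofs of Theorems 1 and 2

**Proof of Theorem 2.** The perturbed slopes have density at most $(2\delta_n)^{-(n-1)}=e^{o(n^2)}$. By Theorem 3 and the Borel–Cantelli lemma, the sequence is almost surely good. Proposition 7 gives existence and identifies all limit points. Proposition 10 gives uniqueness up to $T^*$.

If $u_0$ is nondecreasing, use noise uniform on $[0,\delta_n]$ instead. The scheme preserves $w\ge0$, so we obtain a frozen solution with $v\ge0$. Then
$$\dot m_j=v_x(b_j+,t)-v_x(a_j-,t)\ge0,$$
so no height vanishes and $T^*=\infty$. The nonincreasing case is symmetric. ∎

**Proof of Theorem 1.** Let $\mathcal U$ be the set of admissible data with $T^*=\infty$. Existence and uniqueness follow from Theorem 2. Part (b) is Proposition 12. By Proposition 7 and uniqueness, every good sequence for a datum in $\mathcal U$ converges to its frozen solution.

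For continuity, let $u_0^k\to u_0$ in $C^1$ within $\mathcal U$. By Theorem 2 and its proof, we can choose $n_k\uparrow\infty$ and a discrete solution on mesh $n_k$ such that each of the following is at most $1/k$:

- its error in (G1) relative to $u_0^k$;
- the measure in (G2), with $T=k$ and $\kappa=1/k$;
- its distance in $C([0,k];L^2)$ from the frozen solution with datum $u_0^k$.

These discrete solutions form a good sequence for $u_0$, so they converge to $u$. Hence so do the frozen solutions with data $u_0^k$. This proves (a).

For (c), the mode $\cos k\pi x$ contributes to $w_i(0)$ the term
$$-2n\sin\Big(\frac{k\pi}{2n}\Big)\,\rho_k\xi_k\sin(k\pi x_i).$$
For $1\le k<n$, the vectors $(\sin k\pi x_i)_i$ are orthogonal with norm at least one, and $2n\sin(k\pi/2n)\ge1$. Conditioning on the other modes shows that the density of $w(0)$ is at most
$$\prod_{1\le k<n}\rho_k^{-1}\le e^{Cn^{1+\alpha}}.$$
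By Theorem 3 and Borel–Cantelli, almost surely the measure in (G2) is $O(n^{\alpha-1})$ for all $T$ and $\kappa$. Condition (G1) is immediate. So the sampled sequence is almost surely good, and (c) follows from (b). ∎

## References

1. G. Bellettini, M. Novaga, E. Paolini, *Global solutions to the gradient flow equation of a nonconvex functional*, SIAM J. Math. Anal. 37 (2006), 1657–1687.
2. G. Bellettini, M. Novaga, M. Paolini, C. Tornese, *Convergence of discrete schemes for the Perona–Malik equation*, J. Differential Equations 245 (2008), 892–924.
3. M. Caselli, M. Freguglia, N. Picenni, *On De Giorgi's conjecture about the fourth order regularization of the Perona–Malik equation*, arXiv:2612.04136.
4. M. Colombo, M. Gobbino, *Slow time behavior of the semidiscrete Perona–Malik scheme in dimension one*, arXiv:1012.4406.
5. S. S. Du, C. Jin, J. D. Lee, M. I. Jordan, B. Póczos, A. Singh, *Gradient descent can take exponential time to escape saddle points*, arXiv:1705.10412.
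6. M. Ghisi, M. Gobbino, *Gradient estimates for the Perona–Malik equation*, Math. Ann. 337 (2007), 557–590.
7. M. Ghisi, M. Gobbino, *On the evolution of subcritical regions for the Perona–Malik equation*, Interfaces Free Bound. 13 (2011), 105–125.
8. M. Gobbino, N. Picenni, *Monotonicity properties of limits of solutions to the semi-discrete scheme for the Perona–Malik equation*, arXiv:2304.04729.
9. G. M. Lieberman, *Second Order Parabolic Differential Equations*, World Scientific, 1996, Chapters IV and VI.
10. A. Novick-Cohen, R. L. Pego, *Stable patterns in a viscous diffusion equation*, Trans. Amer. Math. Soc. 324 (1991), 331–351.
11. P. Perona, J. Malik, *Scale-space and edge detection using anisotropic diffusion*, IEEE Trans. Pattern Anal. Mach. Intell. 12 (1990), 629–639.
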